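\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\alg}{\mathfrak{A}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ht}{\tilde H}
\newcommand{\Pt}{\tilde\Psi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[A heavy quantum particle in an interacting medium]{On the master equation for a heavy quantum particle in an interacting medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a quantum particle of mass $1/\ve$ coupled to an infinite interacting many-body system, for instance a Hubbard gas at high temperature. The density and all couplings are fixed and need not be small. The particle is faster than the propagation of signals in the medium. If the medium is a stack of independent layers, any velocity across the layers is allowed.

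Assuming spatial clustering, and nothing about relaxation in time, we prove that for $\ve\to0$ the reduced density matrix converges in trace norm to the solution of the Joos--Zeh master equation, with an explicit error. On longer time scales we derive Newton's equation with a drag force and Langevin fluctuations around its solution. The coefficients are given by convergent non-perturbative formulae.

The proof rests on the fact that the medium ahead of the particle has not yet been disturbed, which remains true when the position is a quantum observable. An application to the damping of interference fringes is also given.
\end{abstract}

\maketitle

\section{Introduction}

A heavy particle which travels through matter loses its quantum coherence long before it loses an appreciable part of its energy. The standard description of this effect is the master equation of Joos and Zeh \cite{JZ}. For a particle with position $Y$ and momentum $Q$ it reads
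\begin{equation}\label{JZ}
\frac{d\rho}{d\tau}=-\frac i2\,[Q^2,\rho]-\sum_{j,k}\Lambda_{jk}\,[Y_j,[Y_k,\rho]] .
\end{equation}
With a friction term added it becomes the equation of Caldeira and Leggett \cite{CL}.

Joos and Zeh started from a formula for a single collision between a heavy and a light particle, and assumed that successive collisions are independent (see also \cite{GF,HS}). Adami, Figari, Finco and Teta \cite{AFFT} proved the collision formula in the limit of small mass ratio, for finitely many light particles which do not interact with each other. They left open the derivation of a master equation for an infinite environment.

Master equations and kinetic equations have been derived for several environments. These include ideal gases coupled to a finite system \cite{Da,Du}, and oscillator or phonon baths coupled to a particle \cite{CEFM,E,AE,DF}. In \cite{GH} a Lindblad equation is obtained from collisions which are taken to be independent. In all these works the constituents of the environment do not interact, and this is what allows one to show that the environment forgets its past. The classical derivations of Langevin dynamics in \cite{DGL,BGS} likewise need an ideal or a rarefied gas. For a dense interacting system the necessary decay of time correlations is out of reach, and De Roeck and Kupiainen describe such reservoirs as ``a far dream'' \cite[\S1.6.2]{DK}. Physical treatments of general media assume a separation of scales (see e.g. \cite{S}).

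In this paper we derive \eqref{JZ}, and the Langevin dynamics which follows it, for dense and strongly interacting media. The only small parameter is the mass ratio. The price is that the particle must be supersonic, i.e. faster than the Lieb--Robinson velocity of the medium. To our knowledge this is the first derivation of either equation for a quantum particle in such an environment.

We now describe the model. The Hamiltonian is
\begin{equation}\label{H}
H=\frac{\ve}{2}P^2+L+W(X)\qquad\text{on }L^2(\R^d)\otimes\mathcal K .
\end{equation}
Here $X,P$ are the position and momentum of the heavy particle, $\hbar=1$, and $L$ generates the dynamics of the medium in the Hilbert space $\mathcal K$. In the main example $L$ describes light fermions which hop on $\Z^d$ and interact with each other, and
\begin{equation}\label{Wlat}
W(x)=\sum_y\Phi(x-y)\,n_y ,
\end{equation}
where $\Phi\in C_c^\infty(\R^d)$ is a real pair potential and $n_y$ is the occupation number of the site $y$. The initial state is a product $\psi\otimes\Omega$. The vector $\Omega$ represents a stationary state of the medium, and $\psi$ is a wave packet whose velocity $\ve P$ is close to a fixed vector $v_0$.

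We find that the centre of the packet follows Newton's equation with a drag force $\bar F(v)$. At times $t=\tau\ve^{-1/2}$ and on lengths $\ve^{1/4}$, where free spreading and decoherence compete, the state seen from this centre obeys \eqref{JZ}. These are the usual time scale and packet width of the Born--Oppenheimer approximation. At later times the fluctuations are those of a classical Langevin equation.

The mechanism is the following. Two distant points of a supersonic trajectory are space-like separated. The Lieb--Robinson bound therefore turns spatial clustering into decay of the force correlations in time. Decay along space-like rays is well known (see e.g. \cite{AD}), and defects with a prescribed supersonic motion were studied in \cite{BD1,BD2,DB}. Our particle has no prescribed motion: it recoils, spreads and becomes entangled with its wake. The key estimate (proposition \ref{fresh}) shows that, wherever the particle is found, the medium ahead of it is in its initial state and is uncorrelated with it. This closes the equations of motion without any expansion in the coupling. The other tools are standard: exponential weights \cite{CT}, operator-valued symbols \cite{T} and corrected test functions \cite{PSV}.

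We do not treat subsonic motion, and in particular not the final approach to thermal equilibrium. The continuum gas of \cite{AFFT} has no maximal velocity and is not among our media.

The paper is organized as follows. In section 2 we state the assumptions and the results. In section 3 we prove theorems 1 and 2, using estimates which are established in sections 4 and 5. In section 6 we compute the coefficients in two limits and discuss the loss of interference.

\section{Results and notation}

The medium is given by a self-adjoint operator $L$ in $\mathcal K$ and a unit vector $\Omega$ with $L\Omega=0$. Mixed stationary states are included through their GNS representation. We write
\[
\omega(A)=\la\Omega,A\Omega\ra,\qquad \alpha_t(A)=e^{itL}Ae^{-itL}.
\]
To each bounded open set $S\subset\R^d$ there corresponds a von Neumann algebra $\alg(S)$ on $\mathcal K$. These algebras increase with $S$, and those of disjoint sets commute. We fix a unit vector $e$ and a radius $r_0$, and denote by $B_x$ the ball of radius $r_0$ around $x$. Finally $U_{x,v}(t,s)$ is the propagator in $\mathcal K$ of the Hamiltonian $L+W(x+tv)$.

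We make the following assumptions, with constants $c_0\ge0$ and $C,\kappa>0$.

\medskip\noindent
(A-1) $W(x)=W(x)^*$ is smooth in $x$ in operator norm. $W(x)$ and each of its derivatives belong to $\alg(B_x)$ and are bounded uniformly in $x$. The map $t\mapsto\alpha_t(W(x))$ is norm continuous.

\medskip\noindent
(A-2) (Finite speed.) Let $A\in\alg(B_y)$ and $\ell\ge1$. Then $\alpha_t(A)$, $t\in\R$, and $U_{x,v}(t,0)^*AU_{x,v}(t,0)$, $t\ge0$, lie within distance $C\|A\|e^{-\kappa\ell}$ of the algebra of
\[
S(y,t,\ell)=\{z:\ |(z-y)\cdot e|<c_0|t|+\ell,\ \ |z-y|<C(|t|+\ell)\},
\]
uniformly in $x,v,y$.

\medskip\noindent
(A-3) (Spatial clustering.) If $S\subset\{z\cdot e<r\}$, $S'\subset\{z\cdot e>r+\ell\}$, $A\in\alg(S)$ and $B\in\alg(S')$, then
\[
|\omega(AB)-\omega(A)\omega(B)|\le C\,(1+\operatorname{diam}(S\cup S'))^C e^{-\kappa\ell}\,\|A\|\,\|B\| .
\]

\noindent
(A-4) (Periodicity.) There is a closed subgroup $\Gamma\subset\R^d$, with $\R^d/\Gamma$ compact, such that $\omega\big(\alpha_{t_1}(W(x_1+y))\cdots\alpha_{t_n}(W(x_n+y))\big)$ does not depend on $y\in\Gamma$.

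\medskip
These assumptions hold in the following examples. In each of them $W$ is given by \eqref{Wlat}, with $n_y$ the translates of any self-adjoint one-site observable. For fermions only even observables are used.

\medskip\noindent
(E-1) \emph{Lattice systems.} Take spins or fermions on $\Z^d$ with any translation invariant interaction of finite range, and $\Gamma=\Z^d$. Then (A-2) is the Lieb--Robinson bound \cite{LR,NSY1,NSY2}, for any $c_0$ above the Lieb--Robinson velocity. It holds uniformly for $U_{x,v}$ because one-site terms are removed by an interaction picture which changes neither the supports nor the norms of the other terms. Assumption (A-3) is known for Gibbs states at high temperature \cite{KGKRE}, for Gibbs states of spin chains at every positive temperature \cite{A}, and for unique gapped ground states \cite{HK,NS}.

\medskip\noindent
(E-2) \emph{Stacks of layers.} In (E-1) let $e$ be a lattice direction, and suppose that no interaction joins different planes orthogonal to $e$. Then $c_0=0$. Moreover (A-3) is trivial when the layers are independent copies of any stationary translation invariant state, at any temperature. If the layers are also given independent uniform shifts in their planes, and $\omega$ includes the average over the shifts, then $\Gamma=\Z e+e^\perp$.

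\medskip\noindent
(E-3) \emph{Amorphous magnets.} Put spins $1/2$ on the points of a stationary hard-core point process with finite range of dependence. Couple them by a bounded $XXZ$ exchange of finite range which depends only on the distance. The product state $\bigotimes_y e^{h\sigma^z_y}/(2\cosh h)$, averaged over the points, is stationary. Here (A-2) holds as in (E-1), distant regions are independent, and $\Gamma=\R^d$.

\medskip
We next define the coefficients. The force at time $t$ on a source which moves along $x+tv$, and was switched on at time $s\le t$, is
\[
f_{x,v}(t,s)=-U_{x,v}(t,s)^*\,\nabla W(x+tv)\,U_{x,v}(t,s).
\]
For self-adjoint $A,B$ put $\omega(A;B)=\operatorname{Re}\omega(AB)-\omega(A)\omega(B)$. For $v\cdot e>c_0$ and $f=f_{x,v}$ let
\begin{equation}\label{coeff}
\begin{aligned}
F(x,v)&=\lim_{s\to-\infty}\omega(f(0,s)),\\
\mathcal C_{jk}(\sigma;x,v)&=\lim_{s\to-\infty}\omega\big(f_j(0,s);f_k(-\sigma,s)\big),\\
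D(x,v)&=\int_0^\infty \mathcal C(\sigma;x,v)\,d\sigma .
\end{aligned}
\end{equation}
By proposition \ref{steady} these limits and the integral converge exponentially fast, and $F,D$ are smooth and $\Gamma$-periodic in $x$. A bar denotes the mean over $x\in\R^d/\Gamma$. The drag force is $\bar F(v)$ and the decoherence matrix is
\[
\Lambda(v)=\tfrac12\big(\bar D(v)+\bar D(v)^T\big)\ge0 .
\]
The classical trajectory is defined by
\begin{equation}\label{newton}
\dot x_t=v_t=\ve p_t,\qquad \dot p_t=\bar F(v_t),\qquad x_0=0,\quad p_0=v_0/\ve .
\end{equation}
We pass to its frame by the unitary map
\[
(\mathcal T_t\varphi)(x)=\ve^{-d/8}\,e^{ip_t\cdot(x-x_t)}\,\varphi\big(\ve^{-1/4}(x-x_t)\big).
\]

Let $\Gamma^*=\{k:\ k\cdot\Gamma\subset2\pi\Z\}$. We call $v_0$ \emph{non-resonant} if $|k\cdot v_0|\ge\gamma|k|^{-p}$ for some $\gamma,p>0$ and all $k\in\Gamma^*\setminus\{0\}$. Almost every $v_0$ is non-resonant. If $\Gamma^*\subset\R e$, so is every $v_0$ with $v_0\cdot e>0$.

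\begin{theorem}\label{th1}
Assume {\rm(A-1)--(A-4)}, and let $v_0$ be non-resonant with $v_0\cdot e>c_0$. Let $\varphi$ be a normalized Schwartz function, and put
\[
\Psi(t)=e^{-itH}(\mathcal T_0\varphi\otimes\Omega),\qquad
\rho^\ve(\tau)=\mathcal T_t^*\,\Tr_{\mathcal K}|\Psi(t)\ra\la\Psi(t)|\;\mathcal T_t,\qquad t=\tau\ve^{-1/2}.
\]
Let $\rho(\tau)$ solve \eqref{JZ} with $\Lambda=\Lambda(v_0)$ and $\rho(0)=|\varphi\ra\la\varphi|$. Then for all $T,\eta>0$ there is a constant $C$ such that, for small $\ve$,
\[
\sup_{0\le\tau\le T}\|\rho^\ve(\tau)-\rho(\tau)\|_1\le C\,\ve^{1/8-\eta}.
\]
For an arbitrary initial density matrix the left hand side still tends to zero.
\end{theorem}

The second result covers times of order $\theta=\ve^{-\nu}$. We consider two cases:
\begin{itemize}
\item[(a)] $1/2\le\nu<1$, and $v_0$ is non-resonant with $v_0\cdot e>c_0$;
\item[(b)] $\nu=1$, $\Gamma^*\subset\R e$, and the solution of $dv/d\tau=\bar F(v)$, $v(0)=v_0$, exists and satisfies $v\cdot e>c_0$ on $[0,T]$.
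\end{itemize}

\begin{theorem}\label{th2}
Assume {\rm(A-1)--(A-4)}, fix $T>0$, and assume {\rm(a)} or {\rm(b)}. Let $\Psi(t)=e^{-itH}(\psi\otimes\Omega)$, where the unit vector $\psi$ may depend on $\ve$ and satisfies, for all $n$,
\begin{equation}\label{init}
\||X|^n\psi\|\le C_n\ve^{-n},\qquad \||\ve P-v_0|^n\psi\|\le C_n\ve^{n/2}.
\end{equation}
There is $m_0=m_0(d)$ such that, for every sufficiently small $\eta>0$ and uniformly for
\[
0\le t\le T\theta,\qquad |a|\le\ve^{-\eta}\theta^{-1/2},\qquad |b|\le\ve^{-1-\eta}\theta^{-3/2},
\]
we have, as $\ve\to0$,
\begin{multline}\label{main}
\big\la\Psi(t),e^{i(a\cdot(P-p_t)+b\cdot(X-x_t))}\Psi(t)\big\ra\\
=\big\la\psi,e^{i(a_0\cdot(P-p_0)+b\cdot X)}\psi\big\ra\,
\exp\Big(-\int_0^t a_s\cdot\Lambda(v_s)a_s\,ds\Big)+O\big(\ve^{-m_0\eta}\theta^{-1/2}\big).
\end{multline}
Here $\dot a_s=-\ve\,(b+\bar F'(v_s)^Ta_s)$ and $a_t=a$, and $\bar F'$ is the Jacobian matrix of $\bar F$.
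\end{theorem}

We add a few comments. The main term in \eqref{main} is the characteristic function of the solution of the Langevin equation
\[
d\xi=\ve\pi\,dt,\qquad d\pi=\ve\bar F'(v_t)\,\pi\,dt+\sqrt{2\Lambda(v_t)}\;dB_t ,
\]
started from the Wigner function of $\psi$. Here $\xi,\pi$ stand for $X-x_t$, $P-p_t$, and $B_t$ is a Brownian motion. Thus the Wigner function solves, in the weak sense, an equation of Caldeira--Leggett type with velocity dependent coefficients. The range of $(a,b)$ matches the size of the fluctuations, which is $\theta^{1/2}$ in momentum and $\ve\theta^{3/2}$ in position.

In case (b) the velocity changes by an amount of order one, and the theorem follows the slowing down for as long as the motion is supersonic. This case includes all chains, the shifted stacks in (E-2), and (E-3). In a crystal with $d\ge2$ the velocity would in general cross resonant (channelling) directions at times of order $1/\ve$. This is why we stop at $\nu<1$ there.

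We shall use the following notation.

\noindent
-- $V=\ve P$ is the velocity operator, and $\{A,B\}=AB+BA$.

\noindent
-- $\eta>0$ is small and fixed, and $g=\ve^{-\eta}$.

\noindent
-- $O_*(m)$ is a quantity of norm at most $C_\eta\,g^{C}m$, where the exponent $C$ depends only on $d$. $O(\ve^\infty)$ is a quantity of norm at most $C_N\ve^N$ for every $N$.

\noindent
-- The constants $C,c,\kappa>0$ do not depend on $\ve$ and may change from line to line.

\section{Proof of theorems 1, 2}

We first prove theorem \ref{th2} and then deduce theorem \ref{th1}. The estimates \eqref{calc} and \eqref{mom}--\eqref{cl2} below are proved in sections 4 and 5.

\medskip\noindent
3.a \emph{A modified kinetic energy}

\medskip
We begin by making the particle supersonic in every state. Take $e$ as first coordinate axis. The velocities $v_t$, $0\le t\le T\theta$, stay in a fixed compact subset of $\{v\cdot e>c_0\}$. We can therefore fix $\delta_0>0$, $c_1>c_0$ and a smooth function $E(v)=\sum_jE_j(v^j)$ such that $w=\nabla E$ is periodic in each variable and
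\begin{equation}\label{E}
E(v)=\tfrac12|v|^2\ \text{ if }|v-v_t|\le2\delta_0\text{ for some }t,\qquad w(v)\cdot e\ge c_1\ \text{ for all }v .
\end{equation}
Put
\[
K=\ve^{-1}E(V),\qquad \Ht=K+L+W(X),\qquad \Pt(t)=e^{-it\Ht}(\psi\otimes\Omega).
\]
We write $\la\cdot\ra_t$ for the expectation in $\Pt(t)$, and $\mathcal D=\partial_t+i[\Ht,\cdot\,]$. We shall apply $\mathcal D$ only to observables of the particle, which commute with $L$. Since $\Pt(t)$ has finite moments of $X$ and $P$ of all orders, $\frac d{dt}\la O_t\ra_t=\la\mathcal DO_t\ra_t$ for all the observables below.

A \emph{symbol of size $m$} is a smooth function $A(x,v)$, possibly depending on $\ve$, with values in the bounded operators on $\mathcal K$. It has the same periods in $v$ as $w$, and its derivatives of order $n$ are bounded by $C_n\,m\,g^{C(1+n)}$ for all $n\ge0$. We expand it in a Fourier series in $v$ and define
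\[
A(x,v)=\sum_y\hat A(x,y)e^{iy\cdot v},\qquad \Op(A)=\sum_y\hat A(X,y)e^{iy\cdot V}.
\]
For symbols $A,A'$ of sizes $m,m'$ we have
\begin{equation}\label{calc}
\begin{gathered}
\Op(A)=O_*(m),\qquad \Op(A)\Op(A')=\Op(AA')+O_*(\ve mm'),\\
i[K,\Op(A)]=\Op(w\cdot\nabla_xA)+O_*(\ve m).
\end{gathered}
\end{equation}
The letter $G$ denotes, up to a phase, a Weyl operator $e^{i(a\cdot P+b\cdot X)}$ with $|a|\le1$ and $|b|\le\ve^{-1/3}$. It satisfies
\begin{equation}\label{shift}
G\Op(A)G^{-1}=\Op\big(A(x+a,v-\ve b)\big).
\end{equation}
Since the force is bounded,
\begin{equation}\label{mom}
\||V-v_0|^n\Pt(t)\|\le C_n(\ve\theta)^n,\qquad 0\le t\le T\theta .
\end{equation}

The medium enters the proof only through the next two estimates. Put
\[
\mathsf F(x,v)=F(x,w(v)),\qquad \mathsf D(x,v)=D(x,w(v)),\qquad f^\circ=-\nabla W(X)-\Op(\mathsf F),
\]
and $\mu=\ve(1+|b|)$. For $2g\le t\le T\theta$ and every scalar symbol $q$ of size $m$,
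\begin{align}
\la\Op(q)f^\circ G\ra_t&=O_*\big(m(|a|+\mu)\big),\label{cl1}\\
\tfrac12\la\{f^\circ,G\}\ra_t&=i\la\Op(\mathsf Da)G\ra_t+O_*(|a|^2+\mu).\label{cl2}
\end{align}

\medskip\noindent
3.b \emph{Averaging over the position}

\medskip
We call a scalar symbol $q$ of size $m$ \emph{regular} if it is $\Gamma$-periodic in $x$ and $|\partial_x^\beta\partial_v^{\beta'}q|\le C_{\beta\beta'}\,m\,g^{C(1+|\beta'|)}$. The entries of $\mathsf F$ and $\mathsf D$ are regular of size one. Write $q=\sum_{k\in\Gamma^*}q_k(v)e^{ik\cdot x}$. Let $\chi$ be a smooth even real function which vanishes near $0$ and equals $1$ outside $(-1,1)$. We define
\[
q^\sharp=\sum_{k\ne0}\frac{\chi(g\,k\cdot w(v))}{i\,k\cdot w(v)}\,q_k(v)\,e^{ik\cdot x}.
\]
Then $q^\sharp$ is regular of size $m$, and products of regular symbols are regular. The multiplier is odd in $k$, so $q^\sharp q$ has mean zero. We claim that, for $m\le1$,
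\begin{equation}\label{cohom}
\la\Op(q-\bar q-w\cdot\nabla_xq^\sharp)\,G\ra_t=O(\ve^\infty),
\end{equation}
and that the same holds with a bounded function of $V$ in place of $G$.

Indeed, the operator $\Op(\cdots)$ in \eqref{cohom} equals
\[
\sum_{k\ne0}e^{ik\cdot X}\,q_k(V)\,(1-\chi)\big(g\,k\cdot w(V)\big).
\]
In case (b) we have $|k\cdot w|\ge c_1|k|$, so this vanishes for small $\ve$. In case (a), non-resonance gives $\eta'>0$ such that $|k\cdot w(v)|\ge1/g$ whenever $0<|k|\le\ve^{-\eta'}$ and $|v-v_0|\le\ve^{(1-\nu)/2}$. The remaining $k$ contribute $O(\ve^\infty)$ because $q$ is smooth in $x$. The remaining $v$ contribute $O(\ve^\infty)$ by \eqref{mom}, since $G$ shifts $V$ by at most $\ve^{2/3}$.

\medskip\noindent
3.c \emph{The velocity follows Newton's equation}

\medskip
We show that
\begin{equation}\label{var}
\la|V-v_t|^2\ra_t=O_*(\ve),\qquad 0\le t\le T\theta .
\end{equation}
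Let $\zeta(v)$ be smooth, equal to $|v|^2$ for $|v|\le1$, at least $1$ elsewhere, and constant near infinity. Up to a constant, $\zeta(V-v_t)$ and its derivatives are superpositions of the operators $e^{iy\cdot V}$ with rapidly decreasing weights. These are Weyl operators with $a=\ve y$ and $b=0$. By Taylor's formula
\[
\mathcal D\,\zeta(V-v_t)=\ve\big(f^\circ+\Op(\mathsf F-\bar{\mathsf F})+\bar F(w(V))-\bar F(v_t)\big)\cdot\nabla\zeta(V-v_t)+O(\ve^2).
\]
We take expectations for $t\ge2g$. The term with $f^\circ$ is $O_*(\ve^2)$ by \eqref{cl1}. Since $\mathcal D\,\nabla\zeta(V-v_t)=O(\ve)$, the estimates \eqref{calc} and \eqref{cohom} show that the second term is
\[
\ve\,\frac d{dt}\la\Op(\mathsf F^\sharp)\cdot\nabla\zeta(V-v_t)\ra_t+O_*(\ve^2).
\]
The rest is at most $C\ve\la\zeta(V-v_t)\ra_t$, because $w(v_t)=v_t$. The initial value and the interval $[0,2g]$ contribute $O_*(\ve)$. Gronwall's lemma gives $\la\zeta(V-v_t)\ra_t=O_*(\ve)$. By \eqref{mom} the region $|V-v_t|>g$ contributes $O(\ve^\infty)$ to the left hand side of \eqref{var}, and \eqref{var} follows.

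We can now compare the two dynamics:
\begin{equation}\label{compare}
\|\Psi(t)-\Pt(t)\|=O_*(\ve^{1/2}),\qquad 0\le t\le T\theta .
\end{equation}
Divide $[0,t]$ into at most $Cg$ intervals $[t_j,t_{j+1}]$ of length at most $1/(\ve g)$. Let $\Xi_j$ be the spectral component of $\Pt(t_j)$ in which $|V-v_{t_j}|\le1/g$. By \eqref{var}, $\|\Pt(t_j)-\Xi_j\|=O_*(\ve^{1/2})$. By \eqref{E},
\[
|H-\Ht|\le C_n\ve^{-1}|V-v_{t_j}|^n\qquad(n\ge2).
\]
Proposition \ref{moments}, with $\delta=1/g$, and Duhamel's formula give $(e^{-isH}-e^{-is\Ht})\Xi_j=O(\ve^\infty)$ for $0\le s\le1/(\ve g)$. Summing over $j$ proves \eqref{compare}. Since $\ve\le1/\theta$, it suffices to prove \eqref{main} for $\Pt$.

\medskip\noindent
3.d \emph{The equation for the Weyl operators}

\medskip
Fix $t,a,b$ as in theorem \ref{th2}, and for $0\le s\le t$ put
\[
G_s=e^{i(a_s\cdot(P-p_s)+b\cdot(X-x_s))}.
\]
We have $a_s=O_*(\theta^{-1/2})$, $\dot a_s=O_*(\theta^{-3/2})$ and $\mu=O_*(\theta^{-1})$. The Weyl relations give
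\begin{align*}
\partial_sG_s&=-\tfrac i2\big\{b\cdot V+a_s\cdot\big(\bar F(v_s)+\bar F'(v_s)(V-v_s)\big),\,G_s\big\},\\
i[K,G_s]&=i\ve^{-1}\big(E(V)-E(V-\ve b)\big)G_s=\tfrac i2\{b\cdot w(V),G_s\}+O(\ve^2|b|^3),\\
i[W(X),G_s]&=i\big(W(X)-W(X+a_s)\big)G_s=-\tfrac i2\{a_s\cdot\nabla W(X),G_s\}+O(|a_s|^3).
\end{align*}
In the last two lines we used the trapezoidal rule. Both errors are $O_*(\theta^{-3/2})$, since $\theta^2\ge1/\ve$. Therefore
\begin{equation}\label{DG}
\mathcal DG_s=\tfrac i2\big\{a_s\cdot f^\circ+\Op(q_1)+h(V),\,G_s\big\}+O_*(\theta^{-3/2}),
\end{equation}
where $q_1=a_s\cdot(\mathsf F-\bar{\mathsf F})$ and
\[
h(v)=b\cdot(w(v)-v)+a_s\cdot\big(\bar F(w(v))-\bar F(v_s)-\bar F'(v_s)(v-v_s)\big).
\]

By \eqref{E},
\[
|h(v)|\le C\big(|a_s|+|b|\,1(|v-v_s|>\delta_0)\big)\min\big(|v-v_s|,\,|v-v_s|^2\big).
\]
In case (a) the term with $b$ is negligible by \eqref{mom}. In case (b) we have $b=O_*(\theta^{-1/2})$. Hence \eqref{var} gives, for $z=0,\pm\ve b$,
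\begin{equation}\label{h}
\la|h(V+z)|\ra_s=O_*(\theta^{-3/2}),\qquad \|h(V+z)\Pt(s)\|=O_*(\theta^{-1}).
\end{equation}
Since $h(V)G_s=G_sh(V+\ve b)$, the Schwarz inequality and the first bound yield $\la\{h(V),G_s\}\ra_s=O_*(\theta^{-3/2})$. We treat the first term of \eqref{DG} by \eqref{cl2}, and in the second we move $G_s$ to the right by \eqref{shift}. For $s\ge2g$ we obtain
\begin{equation}\label{first}
\frac d{ds}\la G_s\ra_s=i\la\Op(q_1)G_s\ra_s-\la\Op(q_2)G_s\ra_s+O_*(\theta^{-3/2}),
\end{equation}
where $q_2=a_s\cdot\mathsf Da_s-\frac i2\,a_s\cdot\nabla_xq_1$.

It remains to remove the oscillations in $x$. Let $q$ be regular of size $m\le1$, with $\partial_sq$ regular of size $m/\theta$. Then, for $s\ge 2g$,
\begin{equation}\label{corr}
\frac d{ds}\la\Op(q^\sharp)G_s\ra_s=\la\Op(q-\bar q)G_s\ra_s+i\la\Op(q^\sharp q_1)G_s\ra_s+O_*(m/\theta).
\end{equation}
The first term comes from $\mathcal D\Op(q^\sharp)$, by \eqref{calc} and \eqref{cohom}. To evaluate $\la\Op(q^\sharp)\mathcal DG_s\ra_s$ we insert \eqref{DG}. The term with $h$ is $O_*(m/\theta)$ by the second bound in \eqref{h}. In the other two terms we move $G_s$ to the right at a cost $O_*(m/\theta)$. The term with $f^\circ$ is then $O_*(m/\theta)$ by \eqref{cl1}, and \eqref{corr} follows.

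We apply \eqref{corr} first to $q_1$, with $m=\theta^{-1/2}$. We then apply it to $q_3=q_1^\sharp q_1-q_2$, with $m=\theta^{-1}$. The mean of $q_3$ is $-a_s\cdot\Lambda(w(v))a_s$. Put
\[
Z(s)=\big\la\big(1-i\Op(q_1^\sharp)-\Op(q_3^\sharp)\big)G_s\big\ra_s=\la G_s\ra_s+O_*(\theta^{-1/2}).
\]
Then \eqref{first} becomes
\begin{align*}
\dot Z(s)&=-\la a_s\cdot\Lambda(w(V))a_s\,G_s\ra_s+O_*(\theta^{-3/2})\\
&=-a_s\cdot\Lambda(v_s)a_s\,Z(s)+O_*(\theta^{-3/2}),
\end{align*}
where the last step uses \eqref{var}. On $[0,2g]$ the function $\la G_s\ra_s$ changes by $O_*(\theta^{-1/2})$, by \eqref{DG} and \eqref{h}. Since $\Lambda\ge0$, integration up to $t\le T\theta$ gives \eqref{main}. This proves theorem \ref{th2}. \qed

\medskip\noindent
3.e \emph{Convergence in trace norm}

\medskip
Take $\nu=1/2$ and $\psi=\mathcal T_0\varphi$, which satisfies \eqref{init}. For a trace class operator $\varrho$ put $\hat\varrho(\alpha,\beta)=\Tr\varrho\,e^{i(\alpha\cdot Q+\beta\cdot Y)}$. The solution of \eqref{JZ} is given by
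\begin{equation}\label{sol}
\hat\rho(\tau;\alpha,\beta)=\hat\rho(0;\alpha+\tau\beta,\beta)\,\exp\Big(-\int_0^\tau(\alpha+\sigma\beta)\cdot\Lambda(v_0)(\alpha+\sigma\beta)\,d\sigma\Big).
\end{equation}
We use \eqref{main} with $a=\ve^{1/4}\alpha$ and $b=\ve^{-1/4}\beta$, where $|\alpha|,|\beta|\le g$. Then $v_s=v_0+O(\ve^{1/2})$ and
\[
\ve^{-1/4}a_s=\alpha+\ve^{1/2}(t-s)\beta+O_*(\ve^{1/2}).
\]
Hence $\Delta=\rho^\ve(\tau)-\rho(\tau)$ satisfies $\hat\Delta=O_*(\ve^{1/4})$ for $|\alpha|,|\beta|\le g$. Moreover $|\hat\Delta|\le2$ everywhere.

We conclude by a quantitative form of the fact that weak convergence to a density matrix implies convergence in trace norm \cite{De}. Let $\Pi$ project on the Hermite functions $h_n$ of degree at most $g$. We have
\[
\la h_n,\Delta h_{n'}\ra=(2\pi)^{-d}\int\hat\Delta(\alpha,\beta)\,\big\la h_n,e^{-i(\alpha\cdot Q+\beta\cdot Y)}h_{n'}\big\ra\,d\alpha\,d\beta .
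\]
The last factor is at most $1$ in modulus. Repeated commutation with $Y$ and $Q$ shows that it is also at most $C_Ng^{N/2}|(\alpha,\beta)|^{-N}$ for every $N$. So the region outside $|\alpha|,|\beta|\le g$ contributes $O(\ve^\infty)$. There are at most $Cg^{2d}$ matrix elements, and therefore $\|\Pi\Delta\Pi\|_1=O_*(\ve^{1/4})$.

By \eqref{sol} all moments of $\rho(\tau)$ are bounded on $[0,T]$, so $\Tr\rho(\tau)(1-\Pi)=O(\ve^\infty)$. Both states have trace one, so $\Tr\rho^\ve(\tau)(1-\Pi)=O_*(\ve^{1/4})$. Every density matrix satisfies
\[
\|\varrho-\Pi\varrho\Pi\|_1\le2\big(\Tr\varrho(1-\Pi)\big)^{1/2}.
\]
We get $\|\Delta\|_1=O_*(\ve^{1/8})$, which is the claimed bound because $\eta$ is arbitrary. Both evolutions are linear contractions in trace norm, so the statement for general initial states follows by density. \qed

\section{Estimates for the medium ahead of the particle}

We begin with a source whose motion is prescribed.

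\begin{prop}\label{steady}
Let $v$ range over a compact subset of $\{v\cdot e>c_0\}$, and write $f=f_{x,v}$. The limits in \eqref{coeff} exist. Uniformly in $x$ and $v$, for $s\le-\sigma\le0$,
\begin{gather*}
|\omega(f(0,s))-F(x,v)|\le Ce^{-\kappa|s|},\qquad |\mathcal C(\sigma;x,v)|\le Ce^{-\kappa\sigma},\\
|\omega(f_j(0,s);f_k(-\sigma,s))-\mathcal C_{jk}(\sigma;x,v)|\le Ce^{-\kappa(|s|-\sigma)}.
\end{gather*}
The functions $F$ and $D$ are smooth and $\Gamma$-periodic in $x$, and $\Lambda(v)\ge0$.
\end{prop}

\begin{proof}
By (A-2), $f(t,s)$ is within $Ce^{-\kappa\ell}$ of the algebra of $S(x+tv,t-s,\ell)$. This set is disjoint from $B_{x+sv}$ when $\ell=(v\cdot e-c_0)(t-s)-r_0$. Hence
\begin{equation}\label{comm}
\|[W(x+sv),f(t,s)]\|\le Ce^{-\kappa(v\cdot e-c_0)(t-s)},
\end{equation}
with constants independent of $v$. Let $A_s$ be a component of $f(t,s)$, or the product $f_j(0,s)f_k(-\sigma,s)$. Since $L\Omega=0$,
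\begin{equation}\label{cook}
\partial_s\,\omega(A_s)=-i\,\omega\big([W(x+sv),A_s]\big).
\end{equation}
Integrating and using \eqref{comm}, we obtain the limits and their rates of convergence.

To bound $\mathcal C(\sigma)$ for large $\sigma$, take $s=-(1+c)\sigma$ and $\ell=c\sigma$. The operators $f(0,s)$ and $f(-\sigma,s)$ are within $Ce^{-\kappa\ell}$ of the algebras of $S(x,(1+c)\sigma,\ell)$ and $S(x-\sigma v,c\sigma,\ell)$. In the direction $e$ these sets are separated by
\[
\big(v\cdot e-(1+2c)c_0-2c\big)\sigma ,
\]
which exceeds $\ell$ if $c$ is small. Their union has diameter at most $C\sigma$. By (A-3) the covariance at this $s$ is exponentially small in $\sigma$, and so is its distance from the limit.

Periodicity follows from the Dyson series and (A-4). For smoothness, note that
\[
F_n=\omega(f(0,-n)),\qquad (D_n)_{jk}=\int_0^n\omega\big(f_j(0,-2n);f_k(-\sigma,-2n)\big)\,d\sigma
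\]
converge to $F$ and $D$ exponentially fast. By Duhamel's formula each of their derivatives in $(x,v)$ grows at most polynomially in $n$. We interpolate between the supremum norm and a derivative of higher order. It follows that all derivatives of $F_{n+1}-F_n$ and $D_{n+1}-D_n$ are exponentially small, locally uniformly in $v$. So $F$ and $D$ are smooth.

Finally, $2\int_0^t(t-\sigma)\,\xi\cdot\bar{\mathcal C}(\sigma)\xi\,d\sigma$ is the mean over $x$ of the limiting variance of $\int_{-t}^0\xi\cdot f(r,s)\,dr$, and is therefore nonnegative. Dividing by $2t$ and letting $t\to\infty$ gives $\xi\cdot\Lambda\xi\ge0$.
\end{proof}

We now return to the quantum particle with Hamiltonian $\Ht$.

\begin{prop}\label{moments}
{\rm(i)} Let $\delta\ge\ve$ and $\||V-v|^n\Xi\|\le C_n\delta^n$ for all $n\ge0$. Then the same bounds hold for $e^{-is\Ht}\Xi$, $0\le s\le C\delta/\ve$, with other constants. In particular \eqref{mom} holds.

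{\rm(ii)} $\||X|^n\Pt(s)\|\le C_n\ve^{-n}$ for $0\le s\le T\theta$. This remains true if $W(X)$ is multiplied by a time-dependent indicator function of $X$.
\end{prop}

\begin{proof}
The commutator of $W(X)$ with a monomial of degree $n$ in $V-v$ is a sum of monomials of degree $n-j$, $j\ge1$, multiplied on the left by operators of norm $O(\ve^j)$. Let $M_n(s)$ be the largest norm of a monomial of degree $n$ applied to $e^{-is\Ht}\Xi$. Duhamel's formula gives
\[
M_n(s)\le M_n(0)+C_n\sum_{j=1}^n\ve^j\int_0^sM_{n-j}(r)\,dr,
\]
and (i) follows by induction on $n$. For \eqref{mom} take $\delta=\ve\theta\ge\ve^{1/2}$.

Likewise, the commutator of $K$ with a monomial in $X$ is a sum of monomials of lower degree, multiplied on the left by uniformly bounded functions of $V$. The rest of the Hamiltonian commutes with $X$. The same induction gives (ii).
\end{proof}

The next estimate replaces the assumption of independent collisions. We write $X_1=X\cdot e$.

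\begin{prop}\label{fresh}
Fix $c>0$. Let $\ell=cg$, $r\in\R$ and $0\le t\le T\theta$. Let $R$ be a bounded operator of the particle with $R=1(X_1\le r)\,R\,1(X_1\le r)$. Let $B\in\alg(S_+)$, where $S_+=\{z:\ z\cdot e>r+\ell,\ |z|<2\ve^{-2}\}$. Then, uniformly in $r$ and $t$,
\[
\la R\otimes B\ra_t=\la R\ra_t\,\omega(B)+O(\ve^\infty)\,\|R\|\,\|B\| .
\]
\end{prop}

\begin{proof}
We first prove the minimal velocity bound
\begin{equation}\label{minvel}
\big\|1(X_1\le r)\,e^{-is\Ht}\,1(X_1\ge r')\big\|\le Ce^{r-r'-c_1s}+O(\ve^\infty),\qquad 0\le s\le T\theta .
\end{equation}
The function $E_1$ is the sum of a linear function and a Fourier series with rapidly decreasing coefficients. We drop the frequencies $|y|>1/\ve$ and call the new Hamiltonian $H'$. Then $H'-\Ht=O(\ve^\infty)$. We have
\[
e^{-X_1}P_1e^{X_1}=P_1-i,\qquad e^{-X_1}e^{iyV_1}e^{X_1}=e^{\ve y}e^{iyV_1}.
\]
Therefore $e^{-X_1}H'e^{X_1}=H'-i\,e\cdot w(V)+O(\ve)$, which is a bounded perturbation of $H'$. Since $e\cdot w\ge c_1$,
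\[
\|e^{-X_1}e^{-isH'}e^{X_1}\|\le e^{-(c_1-C\ve)s},
\]
and \eqref{minvel} follows.

Thus a particle found behind $r$ at time $t$ was behind $r-c_1(t-s)$ at every earlier time $s$. To use this, let
\[
\Sigma_s=\{x:\ x\cdot e\le r-c_1(t-s)+\ell/4,\ \ |x|\le\ve^{-2}\},\qquad W_s=W(X)\,1(X\in\Sigma_s).
\]
Let $U'(s)$ be the propagator of $K+L+W_s$ from time $0$. By Duhamel's formula
\[
\Pt(t)-U'(t)\Pt(0)=-i\int_0^te^{-i(t-s)\Ht}\,1(X\notin\Sigma_s)\,W(X)\,U'(s)\Pt(0)\,ds .
\]
After multiplication by $1(X_1\le r)$ the right hand side is $O(\ve^\infty)$. This follows from \eqref{minvel} where the first condition in $\Sigma_s$ fails, and from proposition \ref{moments}(ii) where the second one fails.

Put $N(s)=e^{-i(t-s)L}U'(s)e^{itL}$. Since $L\Omega=0$, we have $U'(t)\Pt(0)=N(t)\Pt(0)$. Moreover
\[
i\partial_sN(s)=\big(K+\alpha_{s-t}(W_s)\big)N(s),\qquad N(0)=1 .
\]
Let $S_-=\{z:\ z\cdot e<r+\ell/2,\ |z|<2\ve^{-2}\}$. Since $c_1>c_0$, the set $S(x,t-s,\ell/4)$ lies in $S_-$ for every $x\in\Sigma_s$. By (A-2), $\alpha_{s-t}(W(x))$ is within $Ce^{-\kappa\ell/4}$ of a self-adjoint element of $\alg(S_-)$. By (A-1) these elements can be chosen piecewise constant in $(x,s)$. Replacing the generator accordingly, we obtain a unitary $N'=N(t)+O(\ve^\infty)$. Its Dyson series shows that it belongs to the von Neumann algebra $\mathcal B(L^2)\otimes\alg(S_-)$.

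Hence $N'$ commutes with $B$. The partial expectation $A=\la\psi,N'^*RN'\psi\ra_{L^2}$ belongs to $\alg(S_-)$ and has norm at most $\|R\|$. Up to errors of the stated size,
\[
\la R\otimes B\ra_t=\omega(AB),\qquad \la R\ra_t\,\omega(B)=\omega(A)\omega(B).
\]
The claim now follows from (A-3).
\end{proof}

\begin{cor}\label{freshsym}
Let $A$ be a symbol of size one with $|\omega(A(x,v))|\le Ce^{-\kappa g}$. Suppose that, for all $x$ and $v$, $A(x,v)$ is within $Ce^{-\kappa g}$ of the algebra of
\begin{equation}\label{ahead}
\{z:\ (z-x)\cdot e>cg,\ \ |z-x|<Cg\}.
\end{equation}
Let $R_1,R_2$ be operators of the particle, of norm at most $2$, which enlarge supports in position space by at most a distance $2$. Then
\[
\la R_1\Op(A)R_2\ra_t=O(\ve^\infty),\qquad 0\le t\le T\theta .
\]
\end{cor}

\begin{proof}
The Fourier coefficients $\hat A(x,y)$ are averages over $v$, so they have the same two properties as $A$. The terms with $|y|>1/\ve$ contribute $O(\ve^\infty)$ by smoothness. The region $|x|>\ve^{-2}$ contributes $O(\ve^\infty)$ by proposition \ref{moments}(ii).

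Fix $N$. Divide the remaining region into cells $I$ of diameter at most $\ve^N$, and choose $x_I\in I$. Replacing $\hat A(x,y)$ by $\hat A(x_I,y)$ on each cell costs $O_*(\ve^N)$ in total. We are left with polynomially many terms
\[
\big\la R_1\,1(X\in I)\,e^{iy\cdot V}R_2\otimes\hat A(x_I,y)\big\ra_t .
\]
Here $e^{iy\cdot V}$ is a translation by a distance at most $1$. Each term is therefore $O(\ve^\infty)$, by proposition \ref{fresh} with $r=x_I\cdot e+5$ and $\ell=cg/2$. Since $N$ is arbitrary, the corollary follows.
\end{proof}

\section{Commutator estimates and the correlations of the force}

In this section we prove \eqref{calc}, \eqref{cl1} and \eqref{cl2}. We first show that during a time of order $g$ the particle acts on the medium as a source in uniform motion. For a symbol $A$ and $0\le s\le2g$ we define
\[
A^s(x,v)=U_{x,w(v)}(s,0)^*\,A(x+sw(v),v)\,U_{x,w(v)}(s,0).
\]
This map preserves products, and $(A^s)^r=A^{s+r}$. By Duhamel's formula each derivative costs at most a factor $Cg^2$, so $A^s$ has the same size as $A$. For the symbol $\mathsf f=-\nabla W(x)$ we have $\mathsf f^s=f_{x,w(v)}(s,0)$. We also put
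\[
J_s=\int_0^s\mathsf f^r\,dr,\qquad G^{(s)}=e^{isK}Ge^{-isK}.
\]

\begin{prop}\label{egorov}
The estimates \eqref{calc} hold. Moreover, for $A$ of size $m$ and $0\le r,s\le2g$,
\begin{align}
e^{is\Ht}\Op(A)e^{-is\Ht}&=\Op(A^s)+O_*(\ve m),\label{eg1}\\
[G^{(r)},\Op(A)]&=O_*\big(m(|a|+\mu)\big),\label{eg2}\\
e^{is\Ht}G^{(r)}e^{-is\Ht}&=\big(1+i\Op(a\cdot J_s)\big)G^{(r+s)}+O_*(|a|^2+\mu).\label{eg3}
\end{align}
\end{prop}

\begin{proof}
For $|\beta|\le2$, the sum $\sum_y(1+|y|)\sup_x\|\partial_x^\beta\hat A(x,y)\|$ is bounded in terms of $d+4$ derivatives of $A$. It is therefore $O_*(m)$. We also have
\[
e^{iy'\cdot V}\hat A(X,y)=\hat A(X+\ve y',y)\,e^{iy'\cdot V}.
\]
Taylor's formula to first order gives the product rule in \eqref{calc}, and also $\Op(A)^*=\Op(A^*)+O_*(\ve m)$. The operator $K$ is the sum of a term linear in $P$ and of $\ve^{-1}\sum_{y'}\hat E(y')e^{iy'\cdot V}$. Taylor's formula to second order then gives the commutator rule. Integrating that rule we get
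\begin{equation}\label{free}
e^{is(K+L)}\Op(A)e^{-is(K+L)}=\Op\big(\alpha_s(A(x+sw(v),v))\big)+O_*(\ve m).
\end{equation}

Let $\mathcal U_s=e^{is(K+L)}e^{-is\Ht}$ and $u_s(x,v)=e^{isL}U_{x,w(v)}(s,0)$. The symbol $u_s$ has size one and solves
\[
i\partial_su_s=\alpha_s\big(W(x+sw(v))\big)\,u_s .
\]
By \eqref{free} and the product rule, $\Op(u_s)$ solves the equation of $\mathcal U_s$ up to $O_*(\ve)$. Hence
\[
\mathcal U_s=\Op(u_s)+O_*(\ve),\qquad \mathcal U_s^*=\Op(u_s^*)+O_*(\ve).
\]
Together with \eqref{free} this gives \eqref{eg1}.

Next, $G^{(r)}=e^{i\vartheta(V)}G$ with $\vartheta(v)=r\ve^{-1}(E(v)-E(v-\ve b))$. For $r\le4g$ the function $\vartheta$ is a real symbol of size $|b|$. Therefore
\[
\|[e^{i\vartheta(V)},\Op(A)]\|\le\|[\vartheta(V),\Op(A)]\|=O_*(\ve|b|m).
\]
With \eqref{shift} this gives
\[
G^{(r)}\Op(A)=\Op\big(A(x+a,v)\big)G^{(r)}+O_*(\mu m),
\]
and in particular \eqref{eg2}. It also shows that the left hand side of \eqref{eg3} is
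\[
\mathcal U_s^*\,G^{(r+s)}\,\mathcal U_s=\Op\big(u_s(x,v)^*u_s(x+a,v)\big)G^{(r+s)}+O_*(\mu).
\]
By Duhamel's formula $u_s^*\nabla_xu_s=iJ_s$. Expanding in $a$ we obtain \eqref{eg3}.
\end{proof}

\begin{prop}
The estimates \eqref{cl1} and \eqref{cl2} hold.
\end{prop}

\begin{proof}
We have $f^\circ=\Op(\phi)$ with $\phi=\mathsf f-\mathsf F$. Let $g\le s\le2g$, and apply (A-2) with $\ell=(c_1-c_0)g/2$. It shows that $\mathsf f^s(x,v)$ is within $Ce^{-\kappa g}$ of the algebra of a region of the form \eqref{ahead}, the same for all $v$ and $s$. This property passes to products and integrals of such symbols, and to their multiples by scalar symbols. By proposition \ref{steady},
\[
\omega(\phi^s)=\omega\big(f_{x+sw,w}(0,-s)\big)-F(x+sw,w)=O(e^{-\kappa g}),\qquad w=w(v).
\]
Since $|b|\le\ve^{-1/3}$, the frequencies $|y|>1/\ve$ contribute $O(\ve^\infty)$ to the Fourier series of $e^{i\vartheta}$. Thus, up to $O(\ve^\infty)$, the operators $G^{(s)}$ can be used as $R_1$ or $R_2$ in corollary \ref{freshsym}.

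We go back by a time $g$. Proposition \ref{egorov} gives
\[
\la\Op(q)f^\circ G\ra_t=\la\Op(q^g\phi^g)G^{(g)}\ra_{t-g}+O_*\big(m(|a|+\mu)\big).
\]
The first term on the right is negligible by corollary \ref{freshsym}. This proves \eqref{cl1}.

For \eqref{cl2} we keep the term of first order in $a$:
\[
\tfrac12\la\{f^\circ,G\}\ra_t=\tfrac12\la\{\Op(\phi^g),G^{(g)}\}\ra_{t-g}+i\la\Op(A)G^{(g)}\ra_{t-g}+O_*(|a|^2+\mu),
\]
where $A=\frac12\{\phi^g,a\cdot J_g\}$ has size $|a|$. The first term is $O(\ve^\infty)$, again by corollary \ref{freshsym}. The corollary does not yet apply to the second, because $J_g$ contains forces exerted near the point $x$. We therefore go back by a further time $g$:
\[
\la\Op(A)G^{(g)}\ra_{t-g}=\la\Op(A^g)G^{(2g)}\ra_{t-2g}+O_*(|a|^2+\mu),
\]
where
\[
A^g=\frac12\int_0^g\{\phi^{2g},\,a\cdot\mathsf f^{\,2g-\sigma}\}\,d\sigma .
\]
Now every factor lies ahead of $x$. By proposition \ref{steady},
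\[
\omega(A^g)=D(x+2gw,w)\,a+O(e^{-\kappa g})=(\mathsf Da)^{2g}+O(e^{-\kappa g}).
\]
We apply corollary \ref{freshsym} to $A^g-(\mathsf Da)^{2g}$, and then return to time $t$ by \eqref{eg1} and \eqref{eg3}:
\begin{align*}
\la\Op(A^g)G^{(2g)}\ra_{t-2g}&=\la\Op((\mathsf Da)^{2g})G^{(2g)}\ra_{t-2g}+O(\ve^\infty)\\
&=\la\Op(\mathsf Da)G\ra_t+O_*(|a|^2+\mu).
\end{align*}
This proves \eqref{cl2}.
\end{proof}

\section{Application to decoherence}

Special media can be transparent to a supersonic source. This happens for a chain of free fermions \cite{BD1}. We first check that our coefficients do not vanish in general. The following limit holds at any fixed coupling.

\begin{prop}
Let $n$ be a unit vector with $n\cdot e>0$. As $r\to\infty$, the matrix $r\Lambda(rn)$ converges to the symmetric part of
\[
\int_0^\infty\overline{\omega\big(\partial_jW(x);\partial_kW(x-zn)\big)}\;dz ,
\]
where the bar is the mean over $x$.
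\end{prop}

\begin{proof}
Let $v=rn$. We repeat the estimate of $\mathcal C$ in proposition \ref{steady}, with $s=-2\sigma$ and $\ell=\sigma\,v\cdot e/8$. The constants in (A-2) and \eqref{comm} do not depend on $v$. Hence $|\mathcal C(z/r;x,rn)|\le Ce^{-\kappa z}$, uniformly for large $r$.

Now fix $z$. By \eqref{comm} and \eqref{cook}, replacing $s=-\infty$ by $s=-r^{-1/2}$ in the definition of $\mathcal C(z/r)$ gives an error $o(1)$. On the interval $[-r^{-1/2},0]$ the propagator $U_{x,v}$ differs from the free one by $O(r^{-1/2})$. By the norm continuity in (A-1), which passes to $\nabla W$,
\[
\mathcal C_{jk}(z/r;x,rn)\to\omega\big(\partial_jW(x);\partial_kW(x-zn)\big).
\]
We conclude by dominated convergence.
\end{proof}

Consider a lattice system (E-1) with summable correlations, and let $\mathcal S(k)=\sum_y\omega(n_0;n_y)e^{-ik\cdot y}$ be its static structure factor. For $d\ge2$ the proposition gives
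\[
\lim_{r\to\infty}r\Lambda(rn)=\frac{\pi}{(2\pi)^d}\int_{n^\perp}k\otimes k\;|\hat\Phi(k)|^2\,\mathcal S(k)\,dk .
\]
If $\int\Phi\ne0$ and $\mathcal S(0)>0$, this matrix is positive definite on $n^\perp$. A sufficiently fast particle then decoheres in every direction transverse to its motion, however strong the interactions are.

The drag can be computed at weak coupling. Replace $W$ by $\lambda W$. In the examples \eqref{comm} then holds with a factor $\lambda^2$, uniformly for $|\lambda|\le1$. The mean of $\omega(\nabla W(x))$ vanishes, so \eqref{cook} and dominated convergence give
\[
\bar F(v)=-2\lambda^2\int_0^\infty\operatorname{Im}\,\overline{\omega\big(\alpha_\sigma(\nabla W(x+\sigma v))\,W(x)\big)}\;d\sigma+o(\lambda^2),
\]
the bar being again the mean over $x$. This is the golden rule in the form of Van Hove \cite{VH}. For two-level atoms on $\Z^d$ in their ground state, with gap $E_0>0$ and $n_y=\sigma^x_y$, the main term is
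\[
-\lambda^2(2\pi)^{1-d}\int k\,|\hat\Phi(k)|^2\,\delta(k\cdot v-E_0)\,dk .
\]
It opposes the motion, and is not zero unless $\hat\Phi$ vanishes on the plane $k\cdot v=E_0$.

We finally consider the interference experiment discussed in \cite[\S6]{AFFT}. In the moving frame, let $\varphi$ be a superposition of two wave packets centred at $\pm R$, with momenta $\mp R/\tau_*$. They meet at time $\tau_*$. Without the medium their position density then shows fringes of wave vector $2R/\tau_*$. Setting $\alpha=0$ in \eqref{sol}, we see that the medium convolves the free density with a centred Gaussian of covariance $\frac23\tau_*^3\Lambda(v_0)$. The Fourier component of the fringes is therefore multiplied by
\[
\exp\Big(-\frac43\,\tau_*\,R\cdot\Lambda(v_0)R\Big).
\]
By theorem \ref{th1}, this describes the position density of the full many-body dynamics up to an error $C\ve^{1/8-\eta}$ in $L^1$. With finitely many light particles, as in \cite{AFFT}, the limiting dynamics reduces the fringes at once and by a fixed factor. Here the loss of coherence is resolved in time, and its rate is given by the force correlations \eqref{coeff} of the interacting medium.

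\end{document}
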